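\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ve}{\varepsilon}

\title{Induced Zarankiewicz exponents of degenerate graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Erd\H{o}s conjectured that edge density of order $n^{-1/r}$ forces every $r$-degenerate bipartite graph. Hunter, Milojevi\'c, Sudakov, and Tomon conjectured that, in $K_{s,s}$-free hosts, induced copies appear at the same density as ordinary ones. We determine the exponent in both problems for polynomially unbalanced hosts.

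For every $r$-degenerate bipartite $H$, a $K_{s,s}$-free graph with no induced $H$ has $O(nm^{1-1/(r+1)+\ve}+m^C)$ edges between any disjoint sets of sizes $n$ and $m$, where $C$ depends only on $r$ and $\ve$. For every $r\ge2$ the value $1/(r+1)$ is best possible, even for ordinary copies. Erd\H{o}s's value $1/r$ is recovered when $H$ contains no $1$-subdivision of a graph of large average degree. It follows that the ordinary and induced unbalanced exponents agree for every class of bounded expansion, and we compute them.
\end{abstract}

\section{Introduction}

The {\it Tur\'an number} $\ex(n,H)$ is the maximum size of an $n$-vertex graph with no subgraph isomorphic to $H$. For bipartite $H$ its order of magnitude is rarely known. We now know that every rational number in $[1,2]$ is the exponent of some graph (see \cite{BC,REC}). The opposite task is to read the exponent off from the graph, and the classical proposal here is due to Erd\H{o}s. Recall that a graph is {\it $r$-degenerate} if its vertices can be ordered so that each has at most $r$ earlier neighbors.

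\begin{conjecture}[\cite{Erdos}]\label{conj:Erdos}
Every $r$-degenerate bipartite graph $H$ satisfies $\ex(n,H)=O(n^{2-1/r})$.
\end{conjecture}

This holds when one part of $H$ has maximum degree at most $r$ \cite{AKS,Furedi} and for several other families (see \cite{BJST,GJN,WY}). The following bound holds in general.

\begin{theorem}[\cite{AKS}]\label{thm:AKS}
Every $r$-degenerate bipartite graph $H$ satisfies $\ex(n,H)=O(n^{2-1/(4r)})$.
\end{theorem}

A counterexample to Conjecture \ref{conj:Erdos} for $r=2$ was announced in 2026 \cite{OAI}, which raises the question of what should replace $1/r$.

Hunter, Milojevi\'c, Sudakov, and Tomon \cite{HMST} studied the {\it induced Tur\'an number} $\ex^*(n,H,s)$, the maximum size of a $K_{s,s}$-free $n$-vertex graph with no induced copy of $H$. They made the following conjecture.

\begin{conjecture}[\cite{HMST}]\label{conj:HMST}
Every connected bipartite graph $H$ satisfies $\ex^*(n,H,s)=O_{H,s}(\ex(n,H))$.
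\end{conjecture}

They proved that $\ex^*(n,H,s)=O(n^{2-1/r})$ when one part of $H$ has maximum degree at most $r$. Dong, Gao, Li, and Liu \cite{DGLL} treated theta graphs and prisms. Jiang and Longbrake \cite{JL} treated powers of certain trees of height two, and so obtained many induced rational exponents near two. Each of these sharp results relies on the special shape of $H$.

In this paper we find the exact exponent for the whole class of $r$-degenerate graphs, for ordinary and induced copies alike, in the asymmetric (Zarankiewicz) form of the problem. Every bipartite graph $H$ will come with an ordered bipartition $(A,B)$. A {\it copy} of $H$ in a graph with vertex partition $(X,Y)$ must place $A$ in $X$ and $B$ in $Y$. We always write $n=|X|$ and $m=|Y|$. Let $z(n,m,H)$ be the maximum size of a bipartite graph with parts $X,Y$ and no copy of $H$. Let $z^*(n,m,H,s)$ be the maximum number of edges between $X$ and $Y$ in a $K_{s,s}$-free graph $G$ on $X\cup Y$ in which no copy of $H$ is induced. As in \cite{JL}, $G$ may have edges inside $X$ and inside $Y$. Note that $z(n,m,H)\le z^*(n,m,H,s)$ for $s\ge|V(H)|$.

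Given an ordering of $V(H)$, the {\it parents} of a vertex are its earlier neighbors. We call $H$ {\it $(k,r)$-degenerate} if in some ordering each vertex of $A$ has at most $k$ parents and each vertex of $B$ has at most $r$ parents. Thus $r$-degenerate means $(r,r)$-degenerate.

\begin{theorem}[Main theorem]\label{thm:main}
For all positive integers $k,r$ and every $\ve>0$ there is $C=C(k,r,\ve)$ such that, for every $(k,r)$-degenerate graph $H$ and every $s$,
\[z^*(n,m,H,s)=O_{H,s,\ve}\bigl(nm^{1-\frac1{r+1}+\ve}+m^C\bigr).\]
If $k\ge2$, then $\frac1{r+1}$ cannot be replaced by any larger number, even for $z(n,m,H)$.
\end{theorem}

So once $n\ge m^C$, density $m^{-1/(r+1)+\ve}$ forces a large $K_{s,s}$-free graph to contain any given $r$-degenerate bipartite graph as an induced subgraph. Our $C$ is polynomial in $k$, $r$ and $1/\ve$. It is essential that $C$ does not depend on $H$ or $s$, since $K_{s,s}$-freeness alone gives the bound $O(n+m^s)$.

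The same method applies to other classes. For a class $\cH$ of bipartite graphs, let $\alpha(\cH)$ be the supremum of all $\alpha$ for which there is a $C$ such that $z(n,m,H)=O_H(nm^{1-\alpha}+m^C)$ for all $H\in\cH$. Define $\alpha^*(\cH)$ likewise, asking that $z^*(n,m,H,s)=O_{H,s}(nm^{1-\alpha}+m^C)$ for all $H\in\cH$ and all $s$. If $\cH$ has bounded degeneracy, let $r(\cH)$ be the least $r$ such that, for some $k$, all members of $\cH$ are $(k,r)$-degenerate.

\begin{theorem}\label{thm:classes}
Let $\cH$ be a class of bipartite graphs of bounded degeneracy with $r=r(\cH)\ge1$. Then
\[\frac1{r+1}\le\alpha^*(\cH)\le\alpha(\cH)\le\frac1r.\]
If, for some $D$, no member of $\cH$ contains the $1$-subdivision of a graph of average degree greater than $D$, then $\alpha^*(\cH)=\alpha(\cH)=1/r$.
\end{theorem}

The last hypothesis holds for every class of bounded expansion \cite{NO}, and in particular whenever a fixed minor is excluded. For example, planar bipartite graphs are $(6,2)$-degenerate by Euler's formula and include every $K_{2,t}$, so both of their exponents equal $1/2$. For the class of all $r$-degenerate graphs, where $r\ge2$, both exponents equal $1/(r+1)$ by Theorem \ref{thm:main}. In all these cases, therefore, the unbalanced analogue of Conjecture \ref{conj:HMST} holds at the level of exponents. Our upper bounds need $n$ to be a large power of $m$. They do not improve Theorem \ref{thm:AKS} or decide Conjecture \ref{conj:HMST} for balanced hosts.

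For ordinary copies, the upper bound in Theorem \ref{thm:main} can also be obtained by running the two-sided dependent random choice argument of \cite{AKS} with unequal parameters. That argument gives no control over non-edges. For induced copies of general $r$-degenerate graphs, we know of no earlier bound, in any polynomial range of $n$ and $m$ independent of $H$ and $s$, whose saving in the exponent has the correct order $1/r$.

\section{Auxiliary results and deduction of the main results}

Both upper bounds come from one embedding theorem, for which we need the following notion.

\begin{definition}
{\rm Consider an ordering of $V(H)$ whose first vertex $a_0$ lies in $A$. A vertex of $A$ is {\it covered} if all of its parents are adjacent to $a_0$. Two vertices of $B$ are {\it linked} if they are parents of the same uncovered vertex. The ordering is {\it $(k,q)$-tame} if each vertex of $A$ has at most $k$ parents, and each vertex of $B$ has at most $q$ parents and is linked to at most $k$ earlier vertices.}
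\end{definition}

\begin{theorem}\label{thm:embed}
For all positive integers $k,q$ and all $0<\ve<1$ there is a $C$ with the following property. Let $H$ have a $(k,q)$-tame ordering, let $s$ be a positive integer, let $m$ be sufficiently large, and let $n\ge m^C$. If $G$ is a $K_{s,s}$-free graph on $X\cup Y$ with at least $nm^{1-1/q+\ve}$ edges between $X$ and $Y$, then $G$ has an induced copy of $H$.
\end{theorem}

Sharpness comes from the next statement.

\begin{theorem}\label{thm:lower}
For all positive integers $r,C$ and every $\ve>0$ there is a $(2,r)$-degenerate graph $H$ such that $z(n,m,H)\ge nm^{1-\frac1{r+1}-\ve}$ for infinitely many $m$, where $n=m^C$.
\end{theorem}

We also need a way to produce tame orderings.

\begin{lemma}\label{lem:order}
Let $k,r,D$ be positive integers, $k_1=k(2r+1)$ and $k_2=Dk_1^2$. Let $H$ be a $(k,r)$-degenerate graph containing no $1$-subdivision of a graph of average degree greater than $D$. Then $H$, with an isolated vertex added to $A$, has a $(k_2,r)$-tame ordering.
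\end{lemma}

\begin{proof}
We build the ordering from the end by removing vertices of $H$ one at a time, and we put the new vertex first. Let $A',B'$ be the sets of remaining vertices. If some vertex of $A'$ has at most $k_1$ neighbors in $B'$, remove it. Suppose there is no such vertex.

We claim that more than half of the vertices of $B'$ have at most $r$ neighbors in $A'$. This is clear if $A'=\emptyset$. Otherwise, let $B_1$ be the set of these vertices and let $B_2=B'\setminus B_1$. Degeneracy gives $(r+1)|B_2|\le e(A',B_2)\le k|A'|+r|B_2|$. Hence $|B_2|\le k|A'|$ and $e(A',B_2)\le k(r+1)|A'|$. Since $e(A',B')>k_1|A'|$, we get $r|B_1|>kr|A'|$, and so $|B_1|>|B_2|$.

Let $\Lambda$ be the graph on $B'$ in which two vertices are adjacent if they have a common neighbor in $A\setminus A'$. Take a maximal set of edges of $\Lambda$ that are assigned distinct such common neighbors. By the assumption on subdivisions, this set has at most $D|B'|/2$ edges. By maximality, every edge of $\Lambda$ lies in the neighborhood of an assigned vertex. Each vertex of $A\setminus A'$ has at most $k_1$ neighbors in $B'$, so $\Lambda$ has average degree at most $D\binom{k_1}2\le k_2/2$. Hence some vertex of $B'$ has at most $r$ neighbors in $A'$ and degree at most $k_2$ in $\Lambda$. Remove it. Every earlier vertex linked to it is one of its neighbors in $\Lambda$, so the resulting ordering is tame.
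\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:classes} using Theorems \ref{thm:embed} and \ref{thm:lower}]
If $H$ has a $(k,q)$-tame ordering, then $z^*(n,m,H,s)=O(nm^{1-1/q+\ve}+m^{C+1})$. Indeed, the trivial bound $nm$ suffices when $m$ is bounded or $n<m^C$, and otherwise Theorem \ref{thm:embed} applies. The same bound then holds for every induced subgraph of $H$.

Given a $(k,r)$-degenerate graph, add to $A$ a new first vertex adjacent to all of $B$. Every vertex of $A$ is now covered, so the ordering is $(k,r+1)$-tame. This proves the upper bound in Theorem \ref{thm:main}, and Theorem \ref{thm:lower} shows that it is sharp.

In Theorem \ref{thm:classes}, we now have $1/(r+1)\le\alpha^*(\cH)\le\alpha(\cH)$. Under the additional hypothesis, Lemma \ref{lem:order} gives $\alpha^*(\cH)\ge1/r$. It remains to show that $\alpha(\cH)\le1/r$. Let $\alpha>\alpha'>1/r$ and $C>0$ be given. Take an integer $C'\ge C+\alpha$, and then $k$ with $C'/k+1/r<\alpha'$. Some $H\in\cH$ is not $(k,r-1)$-degenerate. It therefore has a nonempty subgraph $H'$ whose degrees exceed $k$ in $A$ and are at least $r$ in $B$. In the random bipartite graph with $n=m^{C'}$ and edge probability $m^{-\alpha'}$, the expected number of copies of $H'$ is at most $m^{(C'/k+1/r-\alpha')e(H')}=o(1)$. So $z(n,m,H)=\Omega(nm^{1-\alpha'})$, which is not $O(nm^{1-\alpha}+m^C)$.
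\end{proof}

It remains to prove Theorems \ref{thm:embed} and \ref{thm:lower}. For the former, we embed the vertices in order, each at random in the common neighborhood of the images of its parents. An unwanted edge can be forced if the image of some non-parent is adjacent to this whole neighborhood. To prevent this, each vertex of $B$ must avoid certain small subsets of $Y$. These subsets may still be much larger than the common neighborhood in which the vertex has to lie. In Section 3 we pass to a host in which common neighborhoods very rarely concentrate on a given small set. In Section 4 we arrange that they are very rarely small. Both exceptional probabilities are low enough to outweigh any bias in the images of the parents, so errors do not accumulate along the ordering.

\section{Notation and regularization}

Throughout Sections 3--5 we work in the setting of Theorem \ref{thm:embed}. By inserting new leaves of $A$ just after $a_0$, we may assume that every vertex of $B$ has exactly $q$ parents. Let $h=|V(H)|$. Set
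\begin{gather*}
\gamma=\frac\ve2,\qquad Q=q+\gamma,\qquad \eta=\frac{\gamma}{2(k+1)},\qquad \delta=\frac{\eta\gamma}{6Q},\qquad K=q(k+4)+1,\\
\ell=k(q+1)+1,\qquad t=\left\lceil\frac{K+k+3+2/\gamma}{\delta}\right\rceil,\qquad \tau=\ell t,\qquad \sigma=\frac1\tau,\\
J=\left\lceil\frac{K+k+1+q\tau}{\delta}\right\rceil,\qquad \lambda=\frac{\sigma}{4J},\qquad C=\frac1\lambda+(k+4+\tau)(q+1)+k+2.
\end{gather*}
None of these depends on $h$ or $s$. Note that $\sigma\le\delta\le\gamma/24$ and $J\ge3\tau$. Asymptotic notation refers to $m\to\infty$ with $k,q,\ve,h,s$ fixed.

For a set or tuple $S$ of vertices, $N^*(S)$ denotes its common neighborhood in $G$, with $N^*(\emptyset)=V(G)$. Tuples may have repeated entries. A vertex is {\it complete} to a set $W$ if it lies in $N^*(W)$. If $|W|\ge s$, then fewer than $s$ vertices are complete to $W$. For nonempty $U\subseteq X$ and $y\in Y$, let $f_U(y)=|N(y)\cap U|/|U|$.

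\begin{lemma}\label{lem:reg}
There are $U\subseteq X$, $Y_0\subseteq Y$ and $\rho\in[1/m,1]$ such that, with $M=|Y_0|$,
\begin{enumerate}[label=(\alph*)]
\item $|U|\ge nm^{-1/\lambda}$, $M\rho^Q\ge m^{\gamma-\sigma}$, and $f_U(y)\ge\rho$ for all $y\in Y_0$;
\item $\sum_{y\in Y}f_{U'}(y)^Q\le m^{\sigma/2}M\rho^Q$ for all $U'\subseteq U$ with $|U'|\ge m^{-J}|U|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Phi(U)=\sum_{y\in Y}f_U(y)^Q$, so that $\Phi(U)\le m$. The density $p$ between $X$ and $Y$ satisfies $mp^q\ge m^{2\gamma}$ and $p\ge1/m$. By convexity, $\Phi(X)\ge mp^Q\ge m^\gamma$. Choose a nonempty $U\subseteq X$ maximizing $\Phi(U)|U|^\lambda$. Comparison with $X$ gives $\Phi(U)\ge m^\gamma$ and $|U|\ge nm^{-1/\lambda}$.

The vertices with $f_U(y)<1/m$ contribute at most $1$ to $\Phi(U)$. By dyadic pigeonholing, there is $\rho\in[1/m,1]$ such that $Y_0=\{y:\rho\le f_U(y)<2\rho\}$ satisfies $M\rho^Q\ge m^{-\sigma/4}\Phi(U)$. This proves (a). For $U'$ as in (b), maximality gives $\Phi(U')\le m^{\lambda J}\Phi(U)\le m^{\sigma/2}M\rho^Q$.
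\end{proof}

Fix these $U,Y_0,\rho$, and let $L=M\rho^q\ge m^{\gamma-\sigma}$. For a tuple $T$ of vertices of $Y_0$ and a tuple $P$ of vertices of $U$, write
\[d(T)=|N^*(T)\cap U|/|U|\qquad\text{and}\qquad\Gamma(P)=N^*(P)\cap Y_0.\]
The next lemma turns Lemma \ref{lem:reg}(b) into bounds on high moments. It is in the spirit of the sifting argument of Kelley and Meka \cite{KM}.

\begin{lemma}\label{lem:moments}
Let $F\subseteq Y_0$, let $1\le j\le Q$ be real, and let $\theta\ge\max\{1,m^{\sigma/2}(|F|/M)^{1-j/Q}M\rho^j\}$. Then $\sum_{T\in F^i}d(T)^j\le(2\theta)^i$ for all integers $0\le i\le J$.
\end{lemma}

\begin{proof}
Denote the sum by $c_i$, so that $c_0=1$. Let $i<J$ and $T\in F^i$. If $d(T)\ge m^{-J}$, put $U'=U\cap N^*(T)$. By H\"older's inequality and Lemma \ref{lem:reg}(b),
\[\sum_{y\in F}d(T,y)^j=d(T)^j\sum_{y\in F}f_{U'}(y)^j\le d(T)^j|F|^{1-j/Q}\bigl(m^{\sigma/2}M\rho^Q\bigr)^{j/Q}\le\theta d(T)^j.\]
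The extensions of all other $T$ contribute at most $m^{i+1-J}\le1$ to $c_{i+1}$. So $c_{i+1}\le\theta c_i+1$, and the lemma follows by induction.
\end{proof}

If $j$ is an integer and $P$ is uniform in $U^j$, then the sum in Lemma \ref{lem:moments} equals $\E|\Gamma(P)\cap F|^i$. Taking $F=Y_0$, we obtain
\begin{align}
\E_{P\in U^j}|\Gamma(P)|^i&\le(m^\sigma M\rho^j)^i\qquad(0\le j\le q,\ 0\le i\le J),\label{eq:mom}\\
\sum_{T\in Y_0^\tau}d(T)^Q&\le m(M\rho^Q)^\tau,\label{eq:momQ}
\end{align}
where the case $j=0$ is trivial. Now let $|F|\le m^{-\eta}M$ and $j=q$. Since $\eta(1-q/Q)=6\delta$, we may take $\theta=m^{\sigma/2-6\delta}L\ge1$, and then $2\theta\le m^{-5\delta}L$. Markov's inequality for the $J$th moment gives
\begin{equation}\label{eq:tail}
\bigl|\{P\in U^q:|\Gamma(P)\cap F|>m^{-4\delta}L\}\bigr|\le m^{-\delta J}|U|^q.
\end{equation}
This is the step for which we took $Q$ strictly larger than $q$.

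\section{Preliminary lemmas}

Let $c=1/(2h(h+\tau))$. Call a nonempty set $W\subseteq V(G)$ {\it pure} if every vertex of $G$ is either complete to $W$ or has fewer than $c|W|$ neighbors in $W$. This is a simple version of the good sets of Malliaris and Shelah \cite{MS}. It plays the role of the lemmas in \cite{HMST,JL} which say that few vertices are dense to a large set.

\begin{lemma}\label{lem:pure}
Every $R\subseteq V(G)$ with $|R|\ge sc^{-s}$ has a pure subset of size at least $c^s|R|$.
\end{lemma}

\begin{proof}
Start with $W=R$. While some vertex $v$ has at least $c|W|$ neighbors in $W$ but is not complete to $W$, replace $W$ by $W\cap N(v)$. The vertices used are distinct and are complete to all later sets. So $s$ steps would produce a $K_{s,s}$, and the procedure stops earlier.
\end{proof}

For every $R\subseteq Y_0$, remove pure subsets given by Lemma \ref{lem:pure} until at most $m^{-\delta}L$ vertices are left. We call the removed sets the {\it cells} of $R$ and the rest its {\it remainder}, and we fix one such partition for each $R$. Every cell has at least $m^{-2\delta}L$ vertices.

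We will choose a tuple $T=(T_1,\dots,T_\ell)$ consisting of blocks $T_i\in Y_0^t$. For $I\subseteq[\ell]$, let $T_I$ consist of the blocks indexed by $I$, and put
\[U_I=U\cap N^*(T_I),\qquad\nu_I=\rho^{t|I|}|U|\ge m^{-\tau}|U|.\]

\begin{definition}
{\rm A set $S\subseteq Y_0$ with $|S|\le k$ is {\it $I$-rich} if $|U_I\cap N^*(S)|\ge m^{-k-3}\nu_I$. A vertex $x\in U_I$ is {\it $I$-sound} if every $S\subseteq\Gamma(x)$ with $|S|\le k$ is $I'$-rich for all $I'\subseteq I$. A set $S$ with $|S|\le k$ is {\it $I$-feasible} if $S\subseteq\Gamma(x)$ for some $I$-sound $x$.}
\end{definition}

These notions depend on $T$ only through $T_I$, and $I$-feasible sets are $I$-rich. By using the same vertex $x$ as a witness, we see that the following holds whenever $i\in I$ and $|S|<k$:
\begin{equation}\label{eq:witness}
\text{if $S$ is $I$-feasible, then $S\cup\{b\}$ is $(I\setminus\{i\})$-feasible for every entry $b$ of $T_i$.}
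\end{equation}

An {\it $i$-request} is a family $\cR$ of pairs $(S,I)$, with $S\subseteq Y_0$ and $I\subseteq[\ell]\setminus\{i\}$, such that the union of all the sets $S$ has at most $k$ elements. There are $O(m^k)$ such families. The {\it target} of $\cR$ is
\[E(\cR)=\{y\in Y_0: S\cup\{y\}\text{ is $I$-feasible for all }(S,I)\in\cR\}.\]
Note that the target of an $i$-request does not depend on the block $T_i$. We choose $T$ by a form of dependent random choice (see \cite{FS}).

\begin{lemma}[Key lemma]\label{lem:key}
There is a choice of $T$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item No two entries of $T$ are adjacent in $G$.
\item $U_{[\ell]}$ is nonempty, and at most $m^{-1/2}|U_{[\ell]}|$ of its vertices are not $[\ell]$-sound.
\item Let $i\in[\ell]$, and let $I_1,\dots,I_q\subseteq[\ell]$ all contain $i$. Then all but at most $m^{-K}\prod_j\nu_{I_j}$ tuples $P\in\prod_jU_{I_j}$ have the following property: for every $i$-request $\cR$, some entry of $T_i$ is not in the remainder of $\Gamma(P)\cap E(\cR)$.
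\end{enumerate}
\end{lemma}

\begin{proof}
Choose $(x,T)$ uniformly among the pairs with $x\in U$ and $T\in\Gamma(x)^\tau$. The average of $|\Gamma(x)|$ over $U$ is at least $M\rho$, so there are at least $|U|(M\rho)^\tau$ such pairs. We show that each property holds with probability $1-o(1)$.

Since $\sigma\tau=1$, the probability that $|\Gamma(x)|<m^{-\sigma}M\rho$ is at most $1/m$. Otherwise $|\Gamma(x)|\ge m^{\gamma-2\sigma}$. By the K\H{o}v\'ari--S\'os--Tur\'an theorem \cite{KST}, $\Gamma(x)$ spans $O(|\Gamma(x)|^{2-1/s})$ edges. Given $x$, the entries of $T$ are independent and uniform in $\Gamma(x)$, and (a) follows.

By \eqref{eq:mom} with $j=1$ and $i=3\tau$, the probability that $|\Gamma(x)|>m^{2\sigma}M\rho$ is at most
\[\frac{(m^\sigma M\rho)^{3\tau}}{(m^{2\sigma}M\rho)^{2\tau}(M\rho)^\tau}=\frac1m.\]
Fix $I\subseteq[\ell]$. For each $T_I$, at most $(m+1)^km^{-k-3}\nu_I=O(m^{-3}\nu_I)$ vertices of $U_I$ are complete to a set $S\subseteq Y_0$ of size at most $k$ that is not $I$-rich. So the number of pairs $(x,T)$ in which $x$ is such a vertex and $|\Gamma(x)|\le m^{2\sigma}M\rho$ is at most
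\[M^{t|I|}\cdot O(m^{-3}\nu_I)\cdot(m^{2\sigma}M\rho)^{\tau-t|I|}=O\bigl(m^{-1}|U|(M\rho)^\tau\bigr).\]
Summing over $I$, we see that $x$ fails to be $[\ell]$-sound with probability $O(1/m)$. Given $T$, the vertex $x$ is uniform in $U_{[\ell]}$, so (b) follows from Markov's inequality.

Each $T$ occurs with probability at most $d(T)/(M\rho)^\tau$. Call $T$ {\it heavy} if $d(T)>m^{2/\gamma}\rho^\tau$. By \eqref{eq:momQ}, the probability that $T$ is heavy is at most
\[\frac{\sum_Td(T)^Q}{(m^{2/\gamma}\rho^\tau)^{Q-1}(M\rho)^\tau}\le m^{1-2(Q-1)/\gamma}\le\frac1m.\]
Every other $T$ occurs with probability at most $m^{2/\gamma}M^{-\tau}$.

Fix $i,I_1,\dots,I_q$ as in (c), and fix an $i$-request $\cR$. Call a pair $(P,T)$ {\it bad} if $P\in\prod_jU_{I_j}$ and all entries of $T_i$ lie in the remainder of $\Gamma(P)\cap E(\cR)$. For $P=(x_1,\dots,x_q)\in U^q$ and $l\in[\ell]$, let $P_l=(x_j:l\in I_j)$, and let $q_l$ be the length of this tuple. Then $q_i=q$ and $\sum_lq_l=\sum_j|I_j|$. In a bad pair we have $T_l\in\Gamma(P_l)^t$ for all $l$. Once $P$ and the blocks $T_l$ with $l\ne i$ are chosen, the remainder is determined, so there are at most $(m^{-\delta}L)^t$ choices for $T_i$. By H\"older's inequality and \eqref{eq:mom}, the number of bad pairs is at most
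\begin{align*}
|U|^q(m^{-\delta}L)^t\,\E_{P\in U^q}\prod_{l\ne i}|\Gamma(P_l)|^t
&\le|U|^q(m^{-\delta}L)^t\prod_{l\ne i}\bigl(\E|\Gamma(P_l)|^\tau\bigr)^{1/\ell}\\
&\le|U|^qm^{-\delta t}\prod_{l=1}^\ell(m^\sigma M\rho^{q_l})^t=m^{1-\delta t}M^\tau\prod_j\nu_{I_j}.
\end{align*}
So the expected number of $P$ for which $(P,T)$ is bad and $T$ is not heavy is at most
\[m^{2/\gamma+1-\delta t}\prod_j\nu_{I_j}\le m^{-K-k-2}\prod_j\nu_{I_j}.\]
Sum this over the $O(m^k)$ requests, apply Markov's inequality, and take a union bound over the $O(1)$ choices of $i,I_1,\dots,I_q$. This gives (c).
\end{proof}

Fix such a $T$. For each $I$ and each $I$-rich $S$, use Lemma \ref{lem:pure} to fix a pure set
\[W(S,I)\subseteq U_I\cap N^*(S)\qquad\text{with}\qquad|W(S,I)|\ge m^{-k-4}\nu_I\ge m^{-k-4-\tau}|U|.\]
Call $Z\subseteq Y_0$ {\it dependent} if, for some $y\in Z$ and some $I$, the set $Z\setminus\{y\}$ is $I$-rich and $y$ is complete to $W(Z\setminus\{y\},I)$. The image of $B$ should contain no dependent set. To achieve this we use a downward induction that is standard in greedy embeddings (see \cite{FS}). A set $Z\subseteq Y_0$ with $|Z|\le k+1$ is {\it dangerous} if it is dependent, or if $|Z|\le k$ and the set
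\[F(Z)=\{y\in Y_0\setminus Z:Z\cup\{y\}\text{ is dangerous}\}\]
has more than $m^{-\eta}M$ elements.

\begin{lemma}\label{lem:empty}
The empty set is not dangerous.
\end{lemma}

\begin{proof}
Write the number of dangerous $j$-sets as $\pi_jM^j/j!$, and put $\pi_{k+2}=0$. The empty set is not dependent, and for $j\ge1$ there are at most $2^\ell s\binom M{j-1}$ dependent $j$-sets. Double counting gives $\pi_j\le2^\ell sj/M+m^\eta\pi_{j+1}$ for $0\le j\le k+1$. Since $M\ge m^{\gamma-\sigma}$, we get $\pi_0=O(m^{(k+1)\eta}/M)=o(1)$. Hence $\pi_0=0$.
\end{proof}

\section{Proof of Theorem \ref{thm:embed}}

Color $B$ greedily by $\chi:B\to[\ell]$ so that each vertex differs in color from the earlier vertices linked to it and from the parents of its parents. This is possible because $\ell>k+qk$. For $u\in A$, let $I_u$ be the set of colors that do not appear on the parents of $u$. Thus
\begin{equation}\label{eq:color}
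\chi(v)\in I_u\quad\text{whenever $u$ is a parent of $v\in B$.}
\end{equation}

Let $v\in B$ have parents $u_1,\dots,u_q$. Call $P\in\prod_jU_{I_{u_j}}$ {\it good for $v$} if it has the property in Lemma \ref{lem:key}(c) for $i=\chi(v)$, and $|\Gamma(P)\cap F(Z)|\le m^{-4\delta}L$ for every non-dangerous $Z$ with $|Z|\le k$. By Lemma \ref{lem:key}(c), \eqref{eq:tail} and the choice of $J$, the number of tuples in this product that are not good for $v$ is at most
\begin{equation}\label{eq:notgood}
m^{-K}\prod_j\nu_{I_{u_j}}+(m+1)^km^{-\delta J}|U|^q\le2m^{-K}\prod_j\nu_{I_{u_j}}.
\end{equation}

We go through the vertices $v$ of $H$ in order. For each we specify a pure set $W_v$ and choose $\phi(v)\in W_v$ uniformly at random. The process stops and {\it fails} as soon as one of the following occurs.
\begin{enumerate}[label=(F\arabic*)]
\item $v=a_0$ and $\phi(v)$ is not $[\ell]$-sound.
\item $v\in B$ and the tuple $P_v$ of images of its parents is not good for $v$. (This is tested before $W_v$ is defined.)
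\item $v\in B$ and $\phi(u)$ is complete to $W_v$ for some earlier $u\in A$ that is not a parent of $v$.
\item $v\in A$ and $\phi(v)$ is complete to one of the sets $W(S,I)$.
\item $v\in B$ and $\phi(v)\in F(Z)$ for some set $Z$ of at most $k$ images of earlier vertices of $B$.
\item $\phi(v)$ equals an earlier image, or $\phi(v)$ is adjacent to a vertex that is an earlier image or an entry of $T$ and is not complete to $W_v$.
\end{enumerate}
We maintain the following invariant.
\begin{itemize}
\item[$(*)$] If $w\in A$ is uncovered and $\Pi$ is the set of its parents embedded so far, then $\phi(\Pi)$ is $([\ell]\setminus\chi(\Pi))$-feasible.
\end{itemize}
It holds at the start, since Lemma \ref{lem:key}(b) shows that the empty set is $[\ell]$-feasible.

Suppose first that $v\in A$, and let $S_v$ be the set of images of its parents. Then $S_v$ is $I_v$-rich. For $v=a_0$ this follows from Lemma \ref{lem:key}(b). For any other covered $v$, it holds because $S_v\subseteq\Gamma(\phi(a_0))$ and $\phi(a_0)$ is $[\ell]$-sound. For uncovered $v$ it follows from $(*)$. We set $W_v=W(S_v,I_v)$.

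Suppose next that $v\in B$, and let $i=\chi(v)$. For every uncovered $w\in A$ of which $v$ is a parent, let $\Pi_w$ be the set of parents of $w$ that precede $v$. Let $\cR_v$ be the family of the pairs
\[\bigl(\phi(\Pi_w),\ [\ell]\setminus\chi(\Pi_w\cup\{v\})\bigr).\]
All vertices of the sets $\Pi_w$ are linked to $v$. So $\cR_v$ is an $i$-request, and $i\notin\chi(\Pi_w)$ for each $w$. By $(*)$ and \eqref{eq:witness}, every entry of $T_i$ lies in $E(\cR_v)$. By \eqref{eq:color}, every entry of $T_i$ also lies in $\Gamma(P_v)$. Since $P_v$ is good for $v$, some entry of $T_i$ lies in a cell of $\Gamma(P_v)\cap E(\cR_v)$. Let $W_v$ be the cell containing the first such entry. As $W_v\subseteq E(\cR_v)$, the invariant is preserved.

\begin{lemma}
The process succeeds with positive probability.
\end{lemma}

\begin{proof}
Whatever has happened before, a vertex $u\in A$ receives any given image with probability at most $m^{k+4}/\nu_{I_u}$. So, for distinct $u_1,\dots,u_j\in A$, the probability that the process embeds them at prescribed vertices is at most
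\begin{equation}\label{eq:spread}
\prod_{l=1}^j\frac{m^{k+4}}{\nu_{I_{u_l}}}\le\left(\frac{m^{k+4+\tau}}{|U|}\right)^j.
\end{equation}
Recall also that $|U|\ge m^{C-1/\lambda}=m^{(k+4+\tau)(q+1)+k+2}$. We bound the probability of each kind of failure at a fixed vertex $v$.

We have $|W_{a_0}|\ge c^s|U_{[\ell]}|$, so (F1) has probability at most $c^{-s}m^{-1/2}$. By \eqref{eq:notgood} and \eqref{eq:spread}, (F2) has probability at most $2m^{-K+q(k+4)}=2/m$.

For (F3), note that $W_v$ is determined by $P_v$ and $\cR_v$, and that fewer than $s$ vertices are complete to it. So $(P_v,\phi(u))$ would have to lie in a fixed family of $O(m^k|U|^q)$ tuples. By \eqref{eq:spread} with $j=q+1$, this has probability $O(m^{-2})$. Similarly, only $O(m^k)$ vertices are complete to one of the sets $W(S,I)$, so (F4) has probability $O(m^{-2})$.

By Lemma \ref{lem:empty} and induction, as long as (F5) has not occurred, no set of at most $k+1$ images of vertices of $B$ is dangerous. Hence each of the $O(1)$ sets $F(Z)$ in (F5) meets $\Gamma(P_v)$ in at most $m^{-4\delta}L$ vertices. Since $W_v\subseteq\Gamma(P_v)$ and $|W_v|\ge m^{-2\delta}L$, (F5) has probability $O(m^{-2\delta})$.

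Finally, $W_v$ is pure, so (F6) has probability at most $h/|W_v|+(h+\tau)c=\frac1{2h}+o(1)$. Summing over $v$, the process fails with probability at most $\frac12+o(1)$.
\end{proof}

Take a successful outcome. The map $\phi$ is injective by (F6). It preserves edges, because each $W_v$ lies in the common neighborhood of the images of the parents of $v$. Suppose that $u$ precedes $v$, that $uv\notin E(H)$, and that $\phi(u)\phi(v)\in E(G)$. Since (F6) did not occur, $\phi(u)$ is complete to $W_v$. There are four cases.
\begin{itemize}
\item If $u\in A$ and $v\in B$, then (F3) occurred at $v$.
\item If $u,v\in A$, then (F4) occurred at $u$.
\item If $u\in B$ and $v\in A$, then $S_v\cup\{\phi(u)\}$ is dependent and hence dangerous. We saw that this is impossible unless (F5) occurs.
\item If $u,v\in B$, then $W_v$ contains an entry $b$ of $T$, and $\phi(u)$ is adjacent to $b$. Since (F6) did not occur at $u$, the vertex $b$ is complete to $W_u$. But $W_u$ also contains an entry of $T$, which contradicts Lemma \ref{lem:key}(a).
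\end{itemize}
So $\phi$ gives an induced copy of $H$, and Theorem \ref{thm:embed} is proved. \hfill$\Box$

\section{Proof of Theorem \ref{thm:lower}}

The notation of this section is independent of that of Sections 3--5. As in \cite{OAI}, the host is a random sample of a graph defined on a discrete cube. We use incidences between points and subcubes. Pairwise intersecting subcubes have a common point, and this point will act as an additional parent of every vertex of $B$.

Choose $0<\xi<1$ with $\frac1{r+1-\xi}<\frac1{r+1}+\ve$. Choose an integer $R$ and a real $\beta>0$ with
\begin{equation}\label{eq:Rbeta}
1+2^r\beta+\sqrt{2^r/R+4^r\beta}\le2^{\xi/2}.
\end{equation}
Then choose integers $D\ge8rC(r+1)/\beta^2$ and $M>2(r+1)D/\xi$.

To define $H$, take $R$ disjoint copies of $K_{r,M}$, with parts $A_j\subseteq A$ of size $r$ and $B_j\subseteq B$ of size $M$. For each pair of vertices of $B=B_1\cup\dots\cup B_R$, add to $A$ a new vertex adjacent to just that pair. Listing first the sets $A_j$, then $B$, and then the new vertices shows that $H$ is $(2,r)$-degenerate.

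Let $\ell$ be a large integer, and put $N=D\ell$, $m=\lfloor2^{(r+1-\xi)\ell}\rfloor$ and $n=m^C$. Assign to each $x\in X$ a uniformly random vector in $\{\pm1\}^N$, also denoted by $x$. Assign to each $y\in Y$ a list of $\ell$ uniformly random pairs $(i,\omega)\in[N]\times\{\pm1\}$. All these choices are independent. A vector $z$ {\it satisfies} $y$ if $z_i=\omega$ for every pair on the list of $y$. Let $G$ be the bipartite graph in which $xy$ is an edge when $x$ satisfies $y$.

Write $\langle u,v\rangle=\frac1N\sum_iu_iv_i$, and let $\mathbf 1$ be the all-ones vector. For $I\subseteq X$, let $x_I$ be the coordinatewise product of the vectors in $I$. Each of the following holds with probability $1-o(1)$ as $\ell\to\infty$.
\begin{enumerate}[label=(\roman*)]
\item $e(G)\ge\frac12nm2^{-\ell}$.
\item $|\langle x_I,\mathbf 1\rangle|\le\beta$ for all $I\subseteq X$ with $1\le|I|\le2r$.
\item If $r+1$ vectors of $\{\pm1\}^N$ all agree in at most $2^{-r+\xi/2}N$ coordinates, then fewer than $M$ vertices of $Y$ are satisfied by all of them.
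\end{enumerate}
For (i), condition on the vectors of $X$. The degrees in $Y$ are then independent, lie in $[0,n]$, and have mean $n2^{-\ell}$. By Chebyshev's inequality, (i) fails with probability at most $2^{\ell+2}/m=o(1)$. By Hoeffding's inequality, (ii) fails with probability at most $2(n+1)^{2r}e^{-\beta^2N/2}=o(1)$. By a union bound, (iii) fails with probability at most
\[2^{(r+1)N}\bigl(m2^{(-r-1+\xi/2)\ell}\bigr)^M\le2^{((r+1)D-M\xi/2)\ell}=o(1).\]
Fix $G$ with all three properties. By (i) and the choice of $\xi$, it has at least $nm^{1-\frac1{r+1}-\ve}$ edges.

Suppose that $G$ contains a copy of $H$, and identify $H$ with this copy. Any two vertices of $B$ have a common neighbor, so no coordinate occurs with both signs on the lists of the vertices of $B$. Hence a single vector $z\in\{\pm1\}^N$ satisfies all of $B$.

Let $w_j$ be the sum of the vectors $x_I$ over the subsets $I\subseteq A_j$ of odd size, and let $w=\sum_jw_j$. Since $\langle x_I,x_{I'}\rangle=\langle x_{I\triangle I'},\mathbf 1\rangle$, property (ii) gives $\langle w,w\rangle\le2^rR+4^rR^2\beta$. By the Cauchy--Schwarz inequality, some $j$ has $\langle z,w_j\rangle\le\sqrt{2^r/R+4^r\beta}$. The proportion of coordinates in which $z$ and the $r$ vectors of $A_j$ all agree is
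\[\frac1N\sum_{i=1}^N\prod_{x\in A_j}\frac{1+x_iz_i}2
=2^{-r}\Bigl(\sum_{\substack{I\subseteq A_j\\|I|\text{ even}}}\langle x_I,\mathbf 1\rangle+\langle z,w_j\rangle\Bigr)\le2^{-r+\xi/2},\]
by (ii) and \eqref{eq:Rbeta}. But these $r+1$ vectors satisfy all $M$ vertices of $B_j$, contradicting (iii). So $G$ has no copy of $H$, which proves Theorem \ref{thm:lower}. \hfill$\Box$

\end{document}
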